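# On base change in $p$-adic families of Bianchi cuspforms: a local–global principle

Claude

*Autonomous unpublished manuscript*

**Abstract.** Calegari and Mazur expect a $p$-adic family of Bianchi cuspforms of parallel weight to have CM or to be a twist of base change. For any imaginary quadratic field and tame level, and for a density-one set of split primes $p$, we prove that this is a local question. A non-CM family is a twist of base change if and only if its two $U$-eigenvalues above $p$ agree up to twist. This includes Hida families and needs no hypothesis on the residual representation. Along the way, we show that Hecke fields over $\mathbf Q(\mu_{p^\infty})$ have unbounded degree in non-CM Bianchi Hida families.

## 1. Introduction

### 1.1. Background

A finite-slope elliptic eigenform moves in a $p$-adic family whose classical points are dense. Over an imaginary quadratic field $K$ this is exceptional. The eigenvariety is a curve over a two-dimensional weight space, while cuspforms occur only in parallel weight. The components over the parallel line are those along which the $p$-adic adjoint $L$-function of Lee–Wu [LW] interpolates adjoint $L$-values of varying weight. They are expected to have a simple description.

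**Conjecture 1** (Calegari–Mazur [CM09]; see also [BW21, §5.3] and [LW, Conjecture 1]). *A parallel weight family of Bianchi cuspforms has CM or is a twist of base change.*

Calegari and Mazur proved an infinitesimal analogue for Artin representations, assuming a strong form of Leopoldt's conjecture. Their work and that of Serban [Ser19] shows, by computation, that certain explicit Hida families have finitely many classical points. Fu [Fu24] proved that the space of cuspforms of fixed level and weight $k$ has dimension $O(k)$, the order of growth of its base-change part.

Suppose that $p=\mathfrak p\bar{\mathfrak p}$ splits in $K$. The local components at $\mathfrak p$ and $\bar{\mathfrak p}$ of a twist of base change are twists of one another. Strong multiplicity one gives the converse if this holds at almost all split primes. We show that, in a family, it suffices to know it at the single prime $p$.

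### 1.2. Main results

Fix a tame level $N$. A *family* is a one-dimensional irreducible component of the parallel eigenvariety (§3.1). It is *non-CM* if it contains a non-CM cuspform. It is a *twist of base change* if all its non-CM cuspforms are. For $v\mid p$, let $S_v$ be the central Hecke operator at $v$ and put
$$\vartheta_v=U_v^2/S_v .$$
Call a family *symmetric* if $\vartheta_{\mathfrak p}=\vartheta_{\bar{\mathfrak p}}$ on it. When $S_{\mathfrak p}=S_{\bar{\mathfrak p}}$, this says that $U_{\mathfrak p}=\pm U_{\bar{\mathfrak p}}$.

A cuspform $\pi$ is *genuine* if it is neither CM nor a twist of base change. It is *$p$-symmetric of type $\chi$* if $\pi_{\mathfrak p}$ is a principal series $\mathrm{Ind}(\mu_1,\mu_2)$ with $\mu_1/\mu_2=\chi^{\pm1}$ on $\mathbf Z_p^\times$, and $\pi_{\bar{\mathfrak p}}$ is a twist of $\pi_{\mathfrak p}$. Let $n(k,\chi)$ be the number of twist classes of genuine $p$-symmetric cuspforms of level $Np^\infty$, weight $k$ and type $\chi$.

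**Theorem 1.2.1** (Proposition 5.3.1 and Theorem 6.2.1). *Given $K$ and $N$, the following hold for all split primes $p$ outside a set of density zero.*

(i) *A non-CM family, ordinary or not, is a twist of base change if and only if it is symmetric.*

(ii) *For each $k$, the number $n(k,\chi)$ is bounded independently of $\chi$.*

Base change supplies of the order of $p^m$ symmetric forms when $\chi$ has conductor $p^m$. By (ii), boundedly many others exist, apart from CM forms.

The proof of (i) uses the following result on Hecke fields. Here $\theta_{\mathfrak q}$ is the twist-invariant square of the Hecke eigenvalue at $\mathfrak q$ (§2.1), and $F=\mathbf Q(\mu_{p^\infty})$.

**Theorem 1.2.2** (proved in §4). *Let $\mathcal X$ be a non-CM family of finite degree over the weight space, for instance a Hida family. Let $0\le k_1<k_2$ be such that all but finitely many points of $\mathcal X$ of weight $z^{k_1}\chi$ or $z^{k_2}\chi$, with $\chi$ of finite order, are classical. Then $[F(\theta_{\mathfrak q}(x)):F]$ is unbounded as $x$ runs through these classical points and $\mathfrak q$ varies.*

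**Remark 1.2.3.** We do not prove Conjecture 1. For the primes in Theorem 1.2.1, we reduce it to the local identity $\vartheta_{\mathfrak p}=\vartheta_{\bar{\mathfrak p}}$ on non-CM families, and we do not establish that identity. The restriction on $p$ enters only through condition $(\mathrm B_p)$ of §5.3.

**Remark 1.2.4.** Theorem 1.2.2 is modelled on Hida's horizontal theorem for elliptic and Hilbert modular forms [Hid11, Hid14], which is stated for a single weight. As recalled in [Stu21, §6.1], that argument uses the finiteness, modulo roots of unity, of Weil $q$-numbers of given weight and bounded degree over $F$.

We cannot use this finiteness, because it fails in that generality. The roots of $Y^2-(\zeta+\zeta^{-1})Y+q$, for $\zeta\in\mu_{p^\infty}$, fall into infinitely many classes. Indeed, if $\alpha$ is a fixed Weil number of absolute value $\sqrt q$ and $\epsilon$ is a root of unity of large order, then $\epsilon\alpha+\overline{\epsilon\alpha}$ has a conjugate close to $2\sqrt q>2$. We instead vary the weight and study the family at a second prime.

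### 1.3. Leitfaden

Being $p$-symmetric is preserved by Galois conjugation, so bounding $n(k,\chi)$ bounds Hecke fields. After preliminaries in §2 and §3, we prove Theorem 1.2.2 in §4.

In §5 we use completed cohomology at an auxiliary prime $\ell$ to place all genuine forms of level $N$ on finitely many affinoid surfaces. This builds on Fu's use of the work of Ardakov–Wadsley. It follows that, for most $p$, boundedly many of these forms in each weight are $p$-symmetric.

In §6 we carry this bound to all $p$-power levels. Here we use Paškūnas's theory to produce classical points, following Pan [Pan22].

### Notation and conventions

- We fix an integer $N\ge3$, so the units of $\mathcal O_K$ inject into $(\mathcal O_K/N)^\times$. *Level $N$* refers to the principal congruence subgroup, and so includes $\Gamma_0(\mathfrak n)$ for $\mathfrak n\mid N$.
- The letters $p,q,\ell$ denote distinct primes that split in $K$ and do not divide $6N$. We write $q\mathcal O_K=\mathfrak q\bar{\mathfrak q}$, and $c$ for complex conjugation.
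- We fix embeddings of $\overline{\mathbf Q}$ into $\mathbf C$, $\overline{\mathbf Q}_p$ and $\overline{\mathbf Q}_\ell$.
- The coefficient field $E$, with integers $\mathcal O$, uniformiser $\varpi$ and residue field $\mathbf F$, is enlarged when necessary. Irreducible means geometrically irreducible.

## 2. Preliminaries on Bianchi cuspforms

This section collects the facts about Hecke eigenvalues and Galois representations that we need.

### 2.1. Hecke eigenvalues

A *cuspform of weight $k\ge0$* is a cuspidal representation $\pi$ of $\mathrm{GL}_2(\mathbf A_K)$, with central character of finite order, a norm twist of which is cohomological for $\mathrm{Sym}^k\otimes\overline{\mathrm{Sym}}^k$. It has *CM* if it is dihedral. A non-CM cuspform is a twist of base change if and only if $\pi^c$ is a twist of $\pi$ [LR98].

If $\pi_{\mathfrak q}$ is unramified, let $r_{\mathfrak q}^{\pm1}$ be the ratio of its Satake parameters and put
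$$\theta_{\mathfrak q}(\pi)=2+r_{\mathfrak q}+r_{\mathfrak q}^{-1}.$$
Up to a root of unity, $q^{k+1}\theta_{\mathfrak q}$ is the square of the $T_{\mathfrak q}$-eigenvalue $a_{\mathfrak q}$.

The group $\mathrm{Aut}(\mathbf C)$ permutes the cuspforms of given weight and level, compatibly with $\theta_{\mathfrak q}$. It preserves being genuine and being $p$-symmetric, and acts on types in the obvious way. By integrality and unitarity,
$$q^{k+1}\theta_{\mathfrak q}(\pi)\ \text{is an algebraic integer, and all conjugates of }\theta_{\mathfrak q}(\pi)\text{ lie in }[0,q+3].\tag{1}$$

### 2.2. Galois representations

Let $\rho_\pi$ be a Galois representation attached to $\pi$ [HLTT16, Sch15]. By [AHTW26], it is de Rham with Hodge–Tate weights differing by $k+1$. Where $\pi$ is unramified, it is crystalline with the expected Frobenius polynomial. Put $\theta_g=(\operatorname{tr}\rho_\pi(g))^2/\det\rho_\pi(g)$, so that $\theta_{\mathrm{Frob}_{\mathfrak q}}=\theta_{\mathfrak q}$.

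**Lemma 2.2.1.** *Let $\pi,\pi'$ be non-CM cuspforms that are not twists of each other. Then $(\rho_\pi,\rho_{\pi'})$ has Zariski dense image in $\mathrm{PGL}_2\times\mathrm{PGL}_2$. Hence a proper closed conjugation-invariant subvariety contains Frobenius elements only for a set of primes of density zero. Moreover, $\theta_{\mathfrak q}(\pi)=0$ holds with density zero for every non-CM $\pi$, and $\theta_{\mathfrak q}(\pi)=\theta_{\bar{\mathfrak q}}(\pi)$ holds with density zero for every genuine $\pi$.*

*Proof.* The representation $\rho_\pi$ is irreducible, since otherwise it would be a sum of algebraic Hecke characters, contradicting cuspidality. It is not induced because $\pi$ is not CM. Its projective image is infinite because its Hodge–Tate weights are distinct. So this image is dense in $\mathrm{PGL}_2$.

If the joint image were not dense, Goursat's lemma would make the two projective representations conjugate. Then $\pi'$ would be a twist of $\pi$ by [Ram00, Theorem 4.1.2]. The density statements follow from the algebraic Chebotarev theorem [Raj98], taking $\pi'=\pi^c$ for the last. ∎

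## 3. The parallel eigenvariety

We recall the eigenvariety in §3.1 and discuss the degree of a family in §3.2.

### 3.1. Families and their classical points

Let $\mathcal W$ be the space of characters of $\mathbf Z_p^\times$. It is a finite union of open discs, and we write $\Lambda$ for the ring of functions bounded by $1$ on one of them.

Let $\mathcal E\to\mathcal W$ be the reduced eigenvariety of tame level $N$ built from overconvergent cohomology, in all degrees, with parallel weights [Han17]. We use the spherical operators away from $Np$ and the operators $U_v,S_v$ for $v\mid p$. Here $S_v$ is the action of the central element $p\in K_v^\times$, normalised to act trivially on the coefficients. The *slope* of a point is the valuation of $U_p=U_{\mathfrak p}U_{\bar{\mathfrak p}}$.

A point of weight $z^k\chi$ is *classical* if its eigensystem occurs in cohomology with algebraic coefficients. It is then either Eisenstein or attached to a cuspform. We use three standard facts.

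- **(E1)** Through the weight and $U_p^{-1}$, a family $\mathcal X$ maps finitely onto the zero locus of an irreducible Fredholm series $F_{\mathcal X}\in1+T\Lambda\{\{T\}\}$ [CoM98, Han17].
- **(E2)** In weight $z^k\chi$ and slope less than $k+1$, the points of $\mathcal E$ are exactly the classical eigensystems [Han17, Theorem 3.2.5].
- **(E3)** Classical points are therefore Zariski dense in $\mathcal X$. Their Galois representations interpolate to a pseudocharacter with values in the ring $\mathbb I_{\mathcal X}$ of functions bounded by $1$ [Che04, Proposition 7.1.1].

Consider a point of weight $z^k\chi$ attached to a cuspform $\pi$. If $\pi_v$ is not a principal series, then $\chi=1$ and $U_v$ has valuation $k/2$. Otherwise the point orders the inducing characters of $\pi_v$, and with a suitable sign convention
$$(\mu_{v,1}/\mu_{v,2})|_{\mathbf Z_p^\times}=\chi,\qquad \vartheta_v=p^{k+1}(\mu_{v,1}/\mu_{v,2})(p).\tag{2}$$
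So the cuspforms on a symmetric family that are principal series above $p$ are $p$-symmetric.

Conversely, let $\pi$ be $p$-symmetric, and order the inducing characters compatibly at the two primes. Since $N\ge 3$, every character of $(\mathcal O_K/p^m)^\times$ extends to a ray class character modulo $Np^m$. After twisting by such a character, $\pi$ gives a finite-slope eigensystem of parallel weight satisfying (2), with $\vartheta_{\mathfrak p}=\vartheta_{\bar{\mathfrak p}}$. We call it a *symmetric refinement* of $\pi$. We call $\pi$ *ordinary* if it has a symmetric refinement of slope zero.

Call a family *genuine* if it contains a genuine cuspform.

**Lemma 3.1.1.** *If $\mathcal X$ is non-CM (resp. genuine), there is a non-zero element of $\mathbb I_{\mathcal X}$ that vanishes at every classical point other than the non-CM (resp. genuine) cuspforms.*

*Proof.* Each point to be excluded satisfies one of the following conditions:

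- the pseudocharacter is $2$ on all commutators;
- it vanishes off $G_L$, for one of the finitely many quadratic extensions $L/K$ unramified outside $Np$;
- in the genuine case, $\theta_{\mathfrak q}=\theta_{\bar{\mathfrak q}}$ for all $\mathfrak q$.

Each condition is the vanishing of a set of elements of $\mathbb I_{\mathcal X}$, and each fails at some point of $\mathcal X$. Take one non-zero element from each set and multiply. ∎

### 3.2. The degree of a family

Let $\deg\mathcal X\in\mathbf N\cup\{\infty\}$ be the degree of $F_{\mathcal X}$ times the generic degree of $\mathcal X$ over the zero locus of $F_{\mathcal X}$. Locally on $\mathcal W$, the parts of $\mathcal X$ of bounded slope are finite and flat. So each weight has at most $\deg\mathcal X$ points of $\mathcal X$ above it.

**Lemma 3.2.1.** *Suppose that finitely many genuine families over one disc have total degree at least $n$. Then there is $h$ such that, for infinitely many $k$, they contain $n$ distinct genuine classical points of weight $z^k$ and slope at most $h$.*

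*Proof.* A non-zero element of $\Lambda$ has finitely many zeros. So we can choose a weight $z^{k_0}$ at which any prescribed finite set of non-zero coefficients of the Fredholm series is non-zero. For suitable $h$, the parts of slope at most $h$ are then finite flat, of total degree at least $n$, over a small closed disc around $z^{k_0}$.

Away from finitely many weights in this disc, they are étale and disjoint, and they avoid the zeros of the functions in Lemma 3.1.1. Now apply (E2). ∎

**Lemma 3.2.2.** *Let $\mathcal X$ have finite degree. Then $\mathbb I_{\mathcal X}$ is a domain integral over $\Lambda$. Away from finitely many weights, its $\overline{\mathbf Q}_p$-points come from points of $\mathcal X$. If $k$ and the conductor of $\chi$ are both large enough, all points of weight $z^k\chi$ are classical.*

*Proof.* Let $b\in\Lambda$ be the leading coefficient of $F_{\mathcal X}$. Away from the finitely many zeros of $b$, the weight map is finite. The characteristic polynomial of an element of $\mathbb I_{\mathcal X}$ has coefficients bounded by $1$ there, so they extend to elements of $\Lambda$. This gives the first two assertions.

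By Weierstrass preparation, the valuation of $b$ is bounded near the boundary of the disc. Hence so are the slopes, and (E2) applies. ∎

## 4. Hecke fields in families

In this section we prove Theorem 1.2.2. Suppose to the contrary that all the degrees in its statement are at most $d$. In §4.1 we show that each $\theta_{\mathfrak q}$ is algebraic over a ring of exponential sums. In §4.2 we read these sums $q$-adically and show that the Satake ratios are single exponentials. In §4.3 we derive a contradiction.

### 4.1. Exponential sums

Put $u=1+p$ and $t=\kappa(u)u^{-k_1}$, where $\kappa$ is the universal weight. Then $\Lambda=\mathcal O[\![t-1]\!]$.

Let $\tilde{\mathbb I}$ be the integral closure of $\mathbb I_{\mathcal X}\otimes\overline{\mathbf Q}_p$ in an algebraic closure of its fraction field. A *point* now means a $\overline{\mathbf Q}_p$-point of $\tilde{\mathbb I}$, and *almost all* means above all but finitely many weights. A non-zero element of $\tilde{\mathbb I}$ is non-zero at almost all points.

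Choose compatible $p$-power roots of $t$ and $u$. This defines $t^e$ and $u^e$ for $e\in\mathbf Q_p$, and $u^e$ is a root of unity only for $e=0$. The $t^e$ span a group algebra
$$\mathcal R=\overline{\mathbf Q}_p[t^{\mathbf Q_p}]\subset\tilde{\mathbb I},$$
which is a normal domain.

A point $x$ has *index $n$* if its weight is $z^{k_1+n}\chi$ for some $\chi$. Then
$$t^e(x)=\xi_x(e)\,u^{ne}$$
for a continuous character $\xi_x:\mathbf Q_p\to\mu_{p^\infty}$, and every such character occurs. Put $n_2=k_2-k_1$. By Lemmas 3.1.1 and 3.2.2, almost all points of index $n$ are non-CM cuspforms when $n\in\{0,n_2\}$ or $n$ is large.

The next lemma combines Loxton's principle with the formal Manin–Mumford theorem. Similar combinations appear in [DZ07] and [Stu21].

**Lemma 4.1.1.** *Let $L/F$ be finite and fix $n$. Suppose that $\theta_{\mathfrak q}(x)$ has degree at most $D$ over $L$ for cuspforms $x$ of index $n$ above infinitely many weights. Then $\theta_{\mathfrak q}$ is a root of a monic polynomial of degree at most $D$ over $\mathcal R$.*

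*Proof.* Write an integer of $\mathbf Q(\zeta_{p^m})$ as $\sum a_i\zeta_{p^m}^i$ in the power basis. The mean square of the absolute values of its conjugates is at least $(p-1)^{-1}\sum a_i^2$. So integers of $F$ with bounded conjugates are sums of boundedly many elements of $\pm\mu_{p^\infty}$.

Choose an $F$-basis of $L$ whose dual basis is integral. By (1), the previous paragraph applies to the coordinates of the coefficients of the minimal polynomial of $q^{k_1+n+1}\theta_{\mathfrak q}(x)$ over $L$. Hence there is a single $P\in L[Y,Z_1,\dots,Z_s]$, monic of degree at most $D$ in $Y$, such that
$$P(\theta_{\mathfrak q}(x),\eta_x)=0\quad\text{for some }\eta_x\in\mu_{p^\infty}^s,$$
for points $x$ above infinitely many weights.

Put $t'=tu^{-n}$. Let $G(t',Z)$ be the resultant of $P$ and the minimal polynomial of $\theta_{\mathfrak q}$ over $\Lambda\otimes\overline{\mathbf Q}_p$. It is a bounded power series in $t'-1$ and the $Z_i-1$. It vanishes at torsion points with infinitely many values of $t'$.

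The torsion zeros of such a series lie on finitely many torsion translates of formal subtori on which it vanishes [Mon81, Ser18]. The coordinate $t'$ is non-constant on one of these. Restricting to a one-parameter subgroup gives
$$G(t',\eta_1t'^{e_1},\dots,\eta_st'^{e_s})=0$$
for some $\eta_i\in\mu_{p^\infty}$ and $e_i\in\mathbf Q_p$. So a conjugate of $\theta_{\mathfrak q}$ over $\Lambda\otimes\overline{\mathbf Q}_p$ satisfies a polynomial of the required kind. Such conjugation preserves $\mathcal R$. ∎

Thus the minimal polynomial of $\theta_{\mathfrak q}$ over $\operatorname{Frac}\mathcal R$ has degree at most $d$ and the form
$$P_{\mathfrak q}=\sum_{i,e}c_{i,e}\,t^e\,Y^i\in\mathcal R[Y].$$
Let $A_{\mathfrak q}\subset\mathbf Q_p$ be the group generated by the exponents $e$ that occur. Put $M_0=n_2\,(d^2)!$, which does not depend on $\mathfrak q$.

**Proposition 4.1.2.** *The $c_{i,e}$ are algebraic. For $e\in A_{\mathfrak q}$, the number $u^e$ is algebraic and satisfies:*

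(i) *$v(u^e)\in M_0^{-1}\mathbf Z$ for every valuation $v$ of $\overline{\mathbf Q}$ with $v(q)=1$;*

(ii) *$|u^e|_w=1$ at every place $w\nmid q$, finite or infinite.*

*Proof.* Put $P_n=\sum c_{i,e}u^{ne}t^eY^i$, which is irreducible. Write $P_n(\xi)$ for its specialisation $t^e\mapsto\xi(e)$. If $x$ has index $n$ and $\sigma\in\mathrm{Aut}(\overline{\mathbf Q}_p/F)$, then $\sigma\theta_{\mathfrak q}(x)$ is a root of $P_n^\sigma(\xi_x)$.

Distinct polynomials $P_n^\sigma$ have non-zero resultant, so their specialisations have no common root for almost all $x$. For $n\in\{0,n_2\}$ there are therefore at most $d$ of them. Hence the $c_{i,e}$ and the $u^{n_2e}$ lie in an extension of $F$ of degree at most $d^2$. Since $q$ is unramified in $F$, this proves (i).

Let $L$ be generated over $F$ by the $c_{i,e}$ and the $u^e$, and let $n$ be large. By Lemma 4.1.1, for almost all $x$ of index $n$, the polynomial $P_n(\xi_x)$ is the minimal polynomial of $\theta_{\mathfrak q}(x)$ over $L$. By (1), the sums
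$$\sum_e c_{i,e}u^{ne}\xi(e)$$
are then real, and bounded at $w$ independently of $n$, whenever $\xi(1)$ has large enough order.

Choose $j$ so that the exponents and their negatives form a set that injects into $p^{-j}\mathbf Z_p/p^j\mathbf Z_p$. Multiply $\xi$ by (extensions of) the characters of this group and apply Fourier inversion. Each $|c_{i,e}u^{ne}|_w$ is then bounded independently of $n$, so $|u^e|_w\le1$ for every exponent $e$. Since the sums are real, the set of exponents is stable under $e\mapsto-e$. This proves (ii). ∎

### 4.2. Variation at a second prime

Fix $\xi$ with $\xi(1)$ of large order. For each large $n$, choose a point $x_n$ of index $n$ with $\xi_{x_n}=\xi$. It gives a cuspform $\pi_n$ of weight $k=k_1+n$ and of a fixed level $Np^m$.

Put $M=d!\,M_0$. Let $q$ satisfy
$$q-1>2M,\qquad \theta_{\mathfrak q}\theta_{\bar{\mathfrak q}}\ne0\ \text{ in }\mathbb I_{\mathcal X}.\tag{3}$$
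Fix an embedding $\overline{\mathbf Q}\to\overline{\mathbf Q}_q$, with valuation $v$.

Call a set of integers *thick* if it has positive upper density. Call a function on an arithmetic progression *analytic* if it is given by a convergent power series on the corresponding $q$-adic disc. If $v(\gamma)=0$, then $n\mapsto\gamma^n$ is analytic on every sufficiently fine progression.

A non-zero analytic function has bounded valuation away from arbitrarily small neighbourhoods of its finitely many zeros. In particular,
$$\text{if $h$ is analytic and $v(h(n))\to\infty$ along a thick set, then $h=0$.}\tag{4}$$

**Lemma 4.2.1.** *There is a thick set on which $v(a_{\mathfrak q}(\pi_n))$ and $v(a_{\bar{\mathfrak q}}(\pi_n))$ are bounded.*

*Proof.* On a fine progression, each non-zero coefficient of $P_{\mathfrak q}(x_n)$ has the form $\sum_\lambda q^{\lambda n}h_\lambda(n)$, with $\lambda\in M_0^{-1}\mathbf Z$ and $h_\lambda$ non-zero and analytic. By Newton polygons, there is a thick set on which
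$$2v(a_{\mathfrak q}(\pi_n))=\lambda n+O(1),\qquad \lambda\in M^{-1}\mathbf Z_{\ge0},$$
and likewise for $\bar{\mathfrak q}$. Suppose that $\lambda>0$.

By [BLZ04, §4.1], if $v(a)\ge\lfloor k/(q-1)\rfloor+j$ with $j\geq 1$, the crystalline representations of weights $\{0,k+1\}$ with Frobenius polynomials $Y^2-aY+q^{k+1}$ and $Y^2+q^{k+1}$ have lattices that are isomorphic modulo $q^j$. The second representation is induced from $\mathbf Q_{q^2}$. So (3) and §2.2 show that the $q$-adic representation of $\pi_n$ satisfies
$$v(\theta_g(\pi_n))\to\infty\qquad\text{for all }g\in G_{K_{\mathfrak q}}\smallsetminus G_{\mathbf Q_{q^2}}\tag{5}$$
along our thick set.

Only finitely many residual eigensystems occur at a fixed level, so we may assume that the residual system is constant. The deformation ring of the adjoint pseudocharacter is noetherian and topologically generated by Frobenius traces. Hence there are split primes $\mathfrak r_1,\dots,\mathfrak r_s\nmid 6Npq$ such that every $\theta_g$ is an integral power series in the $\theta_{\mathfrak r_i}$ on the relevant residue polydisc.

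By Proposition 4.1.2(ii), the coefficients of $P_{\mathfrak r_i}(x_n)$ are analytic in $n$. So the points $(n,\theta_{\mathfrak r_1}(\pi_n),\dots,\theta_{\mathfrak r_s}(\pi_n))$ lie on an affinoid curve finite over a disc. After refining the progression, a thick set of them lies on one irreducible component $C$ contained in the residue polydisc.

Each $\theta_g$ is an analytic function on $C$. For $g$ as in (5), its norm to the disc vanishes by (4), so $\theta_g=0$ on $C$. For infinitely many $n$, the semisimplified local representation of $\pi_n$ at $\mathfrak q$ is therefore invariant under the unramified quadratic twist. This forces $a_{\mathfrak q}(\pi_n)=0$, contradicting (3). The same argument applies to $\bar{\mathfrak q}$. ∎

**Proposition 4.2.2.** *Let $q$ satisfy (3), and let $r\in\tilde{\mathbb I}$ satisfy $2+r+r^{-1}=\theta_{\mathfrak q}$. Then $r=b\,t^e$ for a constant $b$ and some $e\in\mathbf Q_p$.*

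*Proof.* Let
$$Q=\sum_{i,e}b_{i,e}\,t^e\,Y^{D-i}$$
be the minimal polynomial of $r$ over $\operatorname{Frac}\mathcal R$. Its coefficients are integral over $\overline{\mathbf Q}[t^{A_{\mathfrak q}}]$. So the $b_{i,e}$ are algebraic and the exponents lie in $\mathbf QA_{\mathfrak q}$. As $r^{-1}$ is also integral, the constant term is a single monomial, say with exponent $e_0$. We claim that
$$v(u^{De-ie_0})=0\quad\text{whenever }b_{i,e}\ne0\text{ and }v\mid q.\tag{6}$$
This claim is unchanged if $r$ is replaced by $r^{-1}$.

Fix $v$. By Lemma 4.2.1 and (E2), a thick set of the $\pi_n$ gives points of bounded slope on the *$q$-adic* eigenvariety of tame level $Np^m$. Its parts of bounded slope are locally finite over the weight space. Apply this to the function $\vartheta_{\mathfrak q}$ and use (2). After refining the progression and possibly inverting $r$, we find a monic polynomial $H$ with analytic coefficients such that $y_n=q^nr(x_n)$ is a root of $H(n)$ for a thick set of $n$.

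The number $y_n$ is also a root of
$$\tilde Q=\sum_{i,e}b_{i,e}\,\xi(e)\,(q^iu^e)^n\,Y^{D-i}.$$
Let $\Gamma$ be the group generated by $q$ and the $u^e$ that occur. Since the $u^e$ have archimedean absolute value $1$, the generator $q$ is independent of the others, and $\Gamma$ is free. Identifying $\gamma\in\Gamma$ with the sequence $\gamma^n$, we see that $\tilde Q$ is irreducible over $\overline{\mathbf Q}[\Gamma]$.

Let $\mathcal A$ be the ring of analytic functions on a fine enough progression, and let $W$ be a variable. The rule
$$\gamma\longmapsto\big(\gamma q^{-v(\gamma)}\big)^n\,W^{v(\gamma)}$$
embeds $\overline{\mathbf Q}[\Gamma]$ in $\mathcal A[W^{\mathbf Q}]$. The resultant of $\tilde Q$ and $H$ vanishes at $W=q^n$ for a thick set of $n$. Applying (4) to its lowest coefficient in $W$ shows that it is zero.

So $\tilde Q$ has a root that is algebraic over $\mathcal A$. That root is also a root of every polynomial obtained from $\tilde Q$ by rescaling $W$ by an algebraic number. These polynomials are monic and irreducible over $\overline{\mathbf Q}[\Gamma]$, so they all equal $\tilde Q$. Hence $v(q^iu^e)=0$ whenever $b_{i,e}\neq0$, which gives (6).

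By (6), Proposition 4.1.2(ii) and Kronecker's theorem, $u^{De-ie_0}$ is a root of unity. So $De=ie_0$. Thus $Q$ is homogeneous in $Y$ and $t^{e_0/D}$, and the result follows. ∎

### 4.3. Proof of Theorem 1.2.2

By Lemma 2.2.1, condition (3) holds for a density-one set of primes $\mathfrak q$ of $K$. For these, $r_{\mathfrak q}=b_{\mathfrak q}t^{e_{\mathfrak q}}$. This element has degree at most $2\deg\mathcal X$ over $\Lambda\otimes\overline{\mathbf Q}_p$, so $p^je_{\mathfrak q}\in\mathbf Z_p$ for some $j$ independent of $\mathfrak q$.

Choose two non-CM cuspforms $x,x'$ of index $0$ whose characters $\chi$ have large and different conductors. By (2), they are not twists of each other. On the other hand, $t(x)$ and $t(x')$ are roots of unity, so
$$r_{\mathfrak q}(x)^{p^m}=r_{\mathfrak q}(x')^{p^m}$$
for one $m$ and all these $\mathfrak q$. This contradicts Lemma 2.2.1. ∎

## 5. Completed cohomology

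We now work with $\ell$-adic coefficients. The set-up of §5.1 will be used again in §6 with $p$ in place of $\ell$.

### 5.1. The Hecke algebra

Fix a finite-order Hecke character $\omega$ and a parity for the weight. Let $V_k$ be the coefficient system of weight $k$, twisted by a power of the determinant so that its central character depends only on the parity of $k$.

Cuspforms with these data contribute to the completed cohomology $\tilde H^1$ of tame level $N$ with a single central character. Let $\Pi$ be the eigenspace for that character. It is an admissible unitary Banach representation of $\mathrm{GL}_2(\mathbf Q_\ell)^2$. Let $M$ be the dual of its unit ball, and let $H_m\subset\mathrm{SL}_2(\mathbf Z_\ell)^2$ be the principal congruence subgroup of level $\ell^m$. Then $M$ is a finitely generated torsion $\mathcal O[\![H_1]\!]$-module [CE09].

The locally algebraic vectors of $\tilde H^1$ are given by classical $H^1$. This follows from Emerton's spectral sequence [Eme06]: the terms coming from $\tilde H^0$ vanish in degrees $1$ and $2$, by Whitehead's lemmas and the finiteness of $\mathcal O_K^\times$.

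Paškūnas's theory [Paš13] applies to $M$; see [Pan22, §3] and [GN22, Appendix B] for products of groups. It makes two local pseudodeformation rings $R_1,R_2$ of $G_{\mathbf Q_\ell}$, with fixed determinants, act on $M$ through the centre of the category. Here we take products over the finitely many blocks that occur. It also gives
$$M=\mathbf m\,\hat\otimes_{E_1\hat\otimes E_2}(P_1\hat\otimes P_2),$$
where $P_i$ is a projective generator, $E_i=\operatorname{End}P_i$ is finite over $R_i$, and $\mathbf m$ is finitely generated.

Let $\mathbb T$ be the algebra of endomorphisms of $M$ generated by $R_1\hat\otimes R_2$ and the spherical Hecke operators. It is finite over $R_1\hat\otimes R_2$. A $\overline{\mathbf Q}_\ell$-point $x$ of $\mathbb T$ has two semisimple local representations $\rho_1(x),\rho_2(x)$.

Let $\Delta_i$ be the square of the difference of the Sen weights of $\rho_i$. It is analytic on $\mathfrak X=(\operatorname{Spf}\mathbb T)^{\rm rig}$. This follows from Sen's theory in families, using [BC09, Lemma 7.8.11] and the normality of the local spaces [PT21].

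**Proposition 5.1.1.**

(i) *For every $x$, the eigenspace $\Pi[x]$ is non-zero and of finite length. Its constituents have the form $\Pi_1\hat\otimes\Pi_2$, with $\Pi_i$ irreducible and attached to $\rho_i(x)$. The $\mathfrak{sl}_2$-infinitesimal character of $\Pi_i$ is that of $\mathrm{Sym}^k$ exactly when $\Delta_i(x)=(k+1)^2$.*

(ii) *If $\mathbb T/J$ is artinian, then $M/JM$ has finite length as a representation.*

(iii) *A cuspform $\pi$ of level $N\ell^\infty$ with the fixed data, which is a principal series above $\ell$, gives a point $x_\pi$ with its Hecke eigenvalues and with $\Delta_1=\Delta_2=(k+1)^2$. At a place where $\pi$ is non-ordinary, $\rho_i(x_\pi)$ is the irreducible crystabelline representation attached to $k$ and the local component of $\pi$.*

(iv) *If both $\rho_i(x)$ are irreducible and crystabelline with $\Delta_i=(k+1)^2$, then $x$ occurs in classical cohomology of weight $k$, with the corresponding local components.*

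*Proof.* The module $\mathbf m$ is finite and faithful over $\mathbb T$. This gives (ii), and shows that the fibre of $\mathbf m$ at $x$ is non-zero and finite-dimensional. The simple subquotients of this fibre are tensor products of simple $E_i$-modules, and these correspond to the $\Pi_i$ [Paš13]. The infinitesimal character is computed in [Dos12] when $\rho_i(x)$ is irreducible. Otherwise $\Pi_i$ is a constituent of a unitary principal series, and the computation is direct. This proves (i).

For (iii), consider the embeddings of the locally algebraic representation of $\pi$ into its Hecke eigenspace in $\Pi$. They form a finite-dimensional $\mathbb T$-module, and we let $x_\pi$ be an eigensystem in it. For some constituent in (i), each $\Pi_i$ then contains the local factor of that locally algebraic representation. By Frobenius reciprocity, a non-ordinary factor cannot lie in a constituent of a unitary principal series. The rest of (iii), and (iv), follow from the description of locally algebraic vectors in the $p$-adic Langlands correspondence [CDP14, Theorem 1.3]. ∎

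### 5.2. The fibres of the Sen weights

**Proposition 5.2.1.** *For $k>0$, the locus $Z_k=\{\Delta_1=\Delta_2=(k+1)^2\}$ in $\mathfrak X$ has dimension at most $1$.*

*Proof.* Let $\mathcal U_m$ be the affinoid enveloping algebra attached to $H_m$. For a finitely generated Iwasawa module $M'$, put $M'_m=\mathcal U_m\otimes_{\mathcal O[\![H_m]\!]}M'$. We use three facts about canonical dimension.

1. For $m$ large, $\dim M'_m=\dim M'[1/\ell]$ ([ST03, §8], [AW13, §10]).
2. Since $\mathcal U_m$ is Auslander regular, a finitely generated module of dimension $\delta$ has no infinite descending chain whose successive quotients all have dimension $\delta$.
3. The quotient $\mathcal U_{m,k}$ of $\mathcal U_m$ by the infinitesimal character of $V_k$ is a domain of dimension $4$, and $\mathcal O[\![H_m]\!]$ embeds in it ([AW14, Theorems 4.6 and 5.4]; see also [Fu24]).

As $M$ is torsion, the third fact shows that $\mathcal M_m=\mathcal U_{m,k}\otimes M$ has dimension at most $3$.

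Let $x\in Z_k$. Since $k>0$, both factors $\Pi_i$ in Proposition 5.1.1(i) are infinite-dimensional. So the dual of $\Pi_1\hat\otimes\Pi_2$ has dimension at least $2$, and it has the infinitesimal character of $V_k$. Hence $\dim\mathcal M_m/\mathfrak m_x\mathcal M_m\ge2$ for all $m\ge m(x)$.

Suppose that $\dim Z_k\ge2$. Enlarging $E$, we can find $f\in\mathbb T$ and uncountably many $a\in E$ such that $Z_k$ has uncountably many $E$-points with $f=a$. There is then one $m$ such that, for infinitely many $a$, infinitely many of these points have $m(x)\le m$.

The ideals $\mathfrak m_x$ are pairwise comaximal, so the second fact gives $\dim\mathcal M_m/(f-a)\ge3$ for each such $a$. The ideals $(f-a)$ are also pairwise comaximal, so $\dim\mathcal M_m\ge4$. This is a contradiction. ∎

### 5.3. Symmetric forms of level $N$

Consider the following condition on $p$.

> $(\mathrm B_p)$ The number of genuine cuspforms of level $N$ and weight $k$ with $\theta_{\mathfrak p}=\theta_{\bar{\mathfrak p}}$ is bounded independently of $k$.

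**Proposition 5.3.1.** *There are finitely many genuine cuspforms $\pi_1,\dots,\pi_s$ of level $N$ such that $(\mathrm B_p)$ holds whenever $p\neq\ell$ and $\theta_{\mathfrak p}(\pi_j)\ne\theta_{\bar{\mathfrak p}}(\pi_j)$ for all $j$. In particular, $(\mathrm B_p)$ holds outside a set of density zero.*

*Proof.* Finitely many central characters occur at level $N$, so we may fix $\omega$ and the parity. Let $\Sigma\subset\mathfrak X$ be the set of points $x_\pi$ with $\pi$ genuine, of level $N$ and of positive weight.

We first show that $\Sigma$ lies in an affinoid. The point $x_\pi$ is an eigensystem on the lattice $\operatorname{Hom}_{H_1}(V_k^\circ,\Pi^\circ)$. As $H_1$ acts trivially on $V_k^\circ/\varpi$, the reduction of this lattice embeds in a sum of copies of the finite module $(\Pi^\circ/\varpi)^{H_1}$. This module is killed by the $n$-th power of the Jacobson radical of $\mathbb T$, for some $n$ independent of $k$. Hence $|f(x_\pi)|\le|\varpi|^{1/n}$ for every $f$ in the radical, as required.

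Let $Y_1,\dots,Y_s$ be the irreducible components of the Zariski closure of $\Sigma$ in this affinoid. Choose $x_{\pi_j}\in\Sigma\cap Y_j$. Since $\Delta_1=\Delta_2$ on $Y_j$, Proposition 5.2.1 gives $\dim Y_j\le2$.

For $p$ as in the statement, the equation $\theta_{\mathfrak p}=\theta_{\bar{\mathfrak p}}$ therefore cuts out finitely many points and irreducible affinoid curves in $\bigcup Y_j$. A curve on which $\Delta_1$ is constant contains forms of one weight only, so it contains finitely many. On any other curve, the fibres of $\Delta_1$ have bounded cardinality by Weierstrass preparation. This proves $(\mathrm B_p)$. The last assertion follows from Lemma 2.2.1. ∎

## 6. The local–global principle

We return to $p$-adic coefficients. Throughout this section we assume $(\mathrm B_p)$, with bound $b$.

### 6.1. Symmetric forms of level $Np^\infty$

**Lemma 6.1.1.** *The genuine symmetric families over a disc of $\mathcal W$ have total degree at most $4b$.*

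*Proof.* Otherwise Lemma 3.2.1 gives $4b+1$ genuine classical points of weight $z^k$ and bounded slope, with $k$ arbitrarily large. For large $k$ they are not Steinberg, so they come from forms of level $N$. These forms satisfy $\theta_{\mathfrak p}=\theta_{\bar{\mathfrak p}}$ by (2). Each has at most four $p$-stabilisations, which contradicts $(\mathrm B_p)$. ∎

Fix $k$. The finite-order characters of conductor dividing $Np^\infty$ fall into finitely many classes modulo squares. So each twist class counted by $n(k,\chi)$ has a member $\pi$ whose central character $\omega$ lies in a fixed finite set. Then $\pi_{\bar{\mathfrak p}}=\pi_{\mathfrak p}\otimes\epsilon$ with $\epsilon^2=\omega_{\bar{\mathfrak p}}/\omega_{\mathfrak p}$, which leaves finitely many $\epsilon$.

Fix $\omega$ and $\epsilon$, and apply §5.1 at the prime $p$. Let $\mathfrak D\subset\operatorname{Spec}\mathbb T[1/p]$ be the closed subscheme on which $\rho_2$ is the corresponding twist of $\rho_1$. It is finite over $\operatorname{Spec}R_1[1/p]$. By Proposition 5.1.1(iii), it contains $x_\pi$ for each non-ordinary $\pi$ as above.

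**Lemma 6.1.2.** *Let $\pi$ be non-ordinary of type $\chi\neq1$. Suppose that $x_\pi$ lies on a component of $\mathfrak D$ of dimension at least $2$. Then each symmetric refinement of $\pi$ lies on a symmetric family.*

*Proof.* Put $\rho=\rho_1(x_\pi)$. It is irreducible and not isomorphic to $\rho(1)$. So $\mathfrak X_1=(\operatorname{Spf}R_1)^{\rm rig}$ is smooth of dimension $3$ at $\rho$.

The refinement gives a triangulation of $\rho$. Its first parameter $\delta$ has slope strictly between $0$ and $k+1$. By [Col08, Proposition 5.2], this triangulation deforms over a two-dimensional polydisc $\mathcal T$ of characters around $\delta$, with fixed determinant. This gives a map $\mathcal T\to\mathfrak X_1$.

The space $\mathcal T\times_{\mathfrak X_1}\mathfrak D^{\rm rig}$ has dimension at least $2+2-3=1$ at $(\delta,x_\pi)$, and it is finite over $\mathcal T$. So there is a small disc $C$ mapping to it through $(\delta,x_\pi)$, along which the parameter $\delta_y$ is non-constant. We may assume that the slope is constant and that $\rho_1$ is irreducible on $C$.

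Suppose that $y\in C$ satisfies $\delta_y=\delta z^j$ on $\mathbf Z_p^\times$, with $j\ge0$. As $\chi\ne1$, the classification in [Col08] shows that $\rho_1(y)$ is crystabelline, with the same inertial type as $\rho$. By Proposition 5.1.1(iv), $y$ is classical of weight $k+2j$, and its two local components differ by $\epsilon$.

If $\delta_y|_{\mathbf Z_p^\times}$ were constant on $C$, we would obtain infinitely many local components in classical cohomology of fixed weight and level. So it is non-constant, and hence an open map on $C$. There are therefore points $y_n\to(\delta,x_\pi)$ as in the previous paragraph, with $j_n\to\infty$ and $z^{j_n}\to1$ in $\mathcal W$.

Twist the $y_n$ by the character used for the symmetric refinement of $\pi$. This gives classical eigensystems of weight $z^{k+2j_n}\chi$ and constant slope, with $\vartheta_{\mathfrak p}=\vartheta_{\bar{\mathfrak p}}$. They converge to the refinement of $\pi$, and by (E2) they are points of $\mathcal E$ for large $n$.

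These points lie in an affinoid of $\mathcal E$, so infinitely many lie on one irreducible component. That component is a symmetric family and contains their limit. ∎

**Lemma 6.1.3.** *The number of non-ordinary $\pi$ of type $\chi$ for which $x_\pi$ lies on a component of $\mathfrak D$ of dimension at most $1$ is bounded independently of $\chi$.*

*Proof.* Let $I\subset\mathbb T$ be the ideal of the union of these components, and put $\bar M=M/(I,\varpi)$. The ring $\mathbb T/(I,\varpi)$ has dimension at most $1$. Choose $f$ in its radical with artinian quotient. By Proposition 5.1.1(ii), $\bar M/f$ has finite length as a representation.

Let $\mathfrak a$ be the augmentation ideal of $\mathbf F[\![H_1]\!]$. Irreducible mod $p$ representations of $\mathrm{GL}_2(\mathbf Q_p)$ have canonical dimension at most $1$ [Mor13]. So $\dim_{\mathbf F}\bar M/(f,\mathfrak a^n)=O(n^2)$.

Some power $f^r$ kills $\bar M/\mathfrak a$, and hence $f^{rn}$ kills $\bar M/\mathfrak a^n$. It follows that $\dim_{\mathbf F}\bar M/\mathfrak a^n=O(n^3)$. The $H_m$-coinvariants are killed by $\mathfrak a^{6p^m}$. Therefore, for our fixed $k$,
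$$\dim_E\operatorname{Hom}_{H_m}(V_k,\Pi[I])=O(p^{3m}).$$

Let $\chi$ have conductor $p^m$. Each $\pi$ in the statement contributes at least $p^{2m}$ to this dimension, because each of its two principal series has $p^{m-1}(p+1)$ invariants at level $p^m$. Its conjugates under $\operatorname{Gal}(\bar E/E)$ contribute equally, and they realise $\gg p^m$ different types. So the number of such $\pi$ is $O(1)$. ∎

### 6.2. Proof of the main theorem

**Theorem 6.2.1.** *Assume $(\mathrm B_p)$.*

(i) *For each $k$, the number $n(k,\chi)$ is bounded independently of $\chi$.*

(ii) *A non-CM family is a twist of base change if and only if it is symmetric.*

*Proof.* For (i), we may assume that $\chi\ne1$. An ordinary form gives a point of $\mathcal E$ of slope zero and weight $z^k\chi^{\pm1}$. The number of these is bounded, since the slope-zero part of the overconvergent complex has constant rank on each disc.

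The non-ordinary forms covered by Lemma 6.1.2 give points of weight $z^k\chi$ on genuine symmetric families. By Lemma 6.1.1, they make up at most $4b$ twist classes. Lemma 6.1.3, applied to each of the finitely many pairs $(\omega,\epsilon)$, bounds the rest.

For (ii), let $\mathcal X$ be a symmetric non-CM family that is not a twist of base change. Then $\mathcal X$ is genuine, so it has finite degree by Lemma 6.1.1. Fix two large integers $k_1<k_2$. By Lemmas 3.1.1 and 3.2.2, all but finitely many points $x$ of weight $z^{k_i}\chi$ are genuine $p$-symmetric cuspforms of type $\chi$.

The conjugates of such a form over $F(\mu_{p-1})$ are again genuine and $p$-symmetric, with the same weight and type. Since $\theta_{\mathfrak q}$ is twist-invariant,
$$[F(\theta_{\mathfrak q}(x)):F]\le(p-1)\,n(k_i,\chi)\qquad\text{for all }\mathfrak q .$$
The right-hand side is bounded by (i). This contradicts Theorem 1.2.2.

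Conversely, let $\mathcal X$ be a non-CM twist of base change. It has a Zariski dense set of non-CM cuspforms of weight $z^k$, with bounded slope and $k$ large. At these points $\theta_{\mathfrak p}=\theta_{\bar{\mathfrak p}}$. By (2), either $\vartheta_{\mathfrak p}=\vartheta_{\bar{\mathfrak p}}$ or $\vartheta_{\mathfrak p}\vartheta_{\bar{\mathfrak p}}=p^{2k+2}$. The bound on the slope excludes the second case, so $\mathcal X$ is symmetric. ∎

Theorem 1.2.1 follows from Theorem 6.2.1 and Proposition 5.3.1.

## References

- [AHTW26] L. A'Campo, B. Hevesi, J. Thorne, D. Whitmore, *Local-global compatibility of automorphic Galois representations over CM fields at $p$*, arXiv:2607.11763.
- [AW13] K. Ardakov, S. Wadsley, *On irreducible representations of compact $p$-adic analytic groups*, Ann. of Math. 178 (2013).
- [AW14] K. Ardakov, S. Wadsley, *Verma modules for Iwasawa algebras are faithful*, Münster J. Math. 7 (2014).
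- [BW21] D. Barrera Salazar, C. Williams, *Families of Bianchi modular symbols: critical base-change $p$-adic $L$-functions and $p$-adic Artin formalism*, Selecta Math. 27 (2021).
- [BC09] J. Bellaïche, G. Chenevier, *Families of Galois representations and Selmer groups*, Astérisque 324 (2009).
- [BLZ04] L. Berger, H. Li, H. Zhu, *Construction of some families of 2-dimensional crystalline representations*, Math. Ann. 329 (2004).
- [CE09] F. Calegari, M. Emerton, *Bounds for multiplicities of unitary representations of cohomological type in spaces of cusp forms*, Ann. of Math. 170 (2009).
- [CM09] F. Calegari, B. Mazur, *Nearly ordinary Galois deformations over arbitrary number fields*, J. Inst. Math. Jussieu 8 (2009).
- [Che04] G. Chenevier, *Familles $p$-adiques de formes automorphes pour $\mathrm{GL}_n$*, J. reine angew. Math. 570 (2004).
- [CoM98] R. Coleman, B. Mazur, *The eigencurve*, LMS Lecture Note Ser. 254 (1998).
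- [Col08] P. Colmez, *Représentations triangulines de dimension 2*, Astérisque 319 (2008).
- [CDP14] P. Colmez, G. Dospinescu, V. Paškūnas, *The $p$-adic local Langlands correspondence for $\mathrm{GL}_2(\mathbf Q_p)$*, Cambridge J. Math. 2 (2014).
- [Dos12] G. Dospinescu, *Actions infinitésimales dans la correspondance de Langlands locale $p$-adique*, Math. Ann. 354 (2012).
- [DZ07] R. Dvornicich, U. Zannier, *Cyclotomic Diophantine problems*, Duke Math. J. 139 (2007).
- [Eme06] M. Emerton, *On the interpolation of systems of eigenvalues attached to automorphic Hecke eigenforms*, Invent. Math. 164 (2006).
- [Fu24] W. Fu, *Sharp bounds for multiplicities of Bianchi modular forms*, Ann. of Math. 200 (2024).
- [GN22] T. Gee, J. Newton, *Patching and the completed homology of locally symmetric spaces*, J. Inst. Math. Jussieu 21 (2022).
- [Han17] D. Hansen, *Universal eigenvarieties, trianguline Galois representations, and $p$-adic Langlands functoriality*, J. reine angew. Math. 730 (2017).
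- [HLTT16] M. Harris, K.-W. Lan, R. Taylor, J. Thorne, *On the rigid cohomology of certain Shimura varieties*, Res. Math. Sci. 3 (2016).
- [Hid11] H. Hida, *Hecke fields of analytic families of modular forms*, J. Amer. Math. Soc. 24 (2011).
- [Hid14] H. Hida, *Hecke fields of Hilbert modular analytic families*, Contemp. Math. 614 (2014).
- [LR98] E. Lapid, J. Rogawski, *On twists of cuspidal representations of $\mathrm{GL}(2)$*, Forum Math. 10 (1998).
- [LW] P.-H. Lee, J.-F. Wu, *On $p$-adic adjoint $L$-functions for Bianchi cuspforms: the $p$-split case*, arXiv:2306.15441.
- [Mon81] P. Monsky, *On $p$-adic power series*, Math. Ann. 255 (1981).
- [Mor13] S. Morra, *Invariant elements for $p$-modular representations of $\mathrm{GL}_2(\mathbf Q_p)$*, Trans. Amer. Math. Soc. 365 (2013).
- [Pan22] L. Pan, *The Fontaine–Mazur conjecture in the residually reducible case*, J. Amer. Math. Soc. 35 (2022).
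- [Paš13] V. Paškūnas, *The image of Colmez's Montreal functor*, Publ. Math. IHÉS 118 (2013).
- [PT21] V. Paškūnas, S.-N. Tung, *Finiteness properties of the category of mod $p$ representations of $\mathrm{GL}_2(\mathbf Q_p)$*, Forum Math. Sigma 9 (2021).
- [Raj98] C. S. Rajan, *On strong multiplicity one for $\ell$-adic representations*, Int. Math. Res. Not. (1998).
- [Ram00] D. Ramakrishnan, *Modularity of the Rankin–Selberg $L$-series, and multiplicity one for $\mathrm{SL}(2)$*, Ann. of Math. 152 (2000).
- [ST03] P. Schneider, J. Teitelbaum, *Algebras of $p$-adic distributions and admissible representations*, Invent. Math. 153 (2003).
- [Sch15] P. Scholze, *On torsion in the cohomology of locally symmetric varieties*, Ann. of Math. 182 (2015).
- [Ser18] V. Serban, *An infinitesimal $p$-adic multiplicative Manin–Mumford conjecture*, J. Théor. Nombres Bordeaux 30 (2018).
- [Ser19] V. Serban, *A finiteness result for $p$-adic families of Bianchi modular forms*, arXiv:1902.03217.
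- [Stu21] E. Stubley, *Classical forms of weight one in ordinary families*, arXiv:2111.04834.
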